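\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[top=1in,bottom=1in,left=1.1in,right=1.1in]{geometry}
\usepackage{amsmath,amsthm,amssymb,booktabs,algorithm,hyperref}
\newcommand{\eps}{\varepsilon}
\newcommand{\bigo}{\mathcal O}
\newcommand{\gen}{\mathcal L}
\newcommand{\size}[1]{\lvert#1\rvert}
\newcommand{\ceil}[1]{\left\lceil#1\right\rceil}
\DeclareMathOperator{\prob}{\mathcal P}
\DeclareMathOperator{\expect}{\mathbb E}
\DeclareMathOperator{\ld}{ld}
\DeclareMathOperator{\wt}{wt}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}

\title{Mergeable cardinality estimation with\\ the optimal leading constant in expected space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In 2023 Karayel (arXiv:2307.00985) gave a history-independent, mergeable cardinality estimator that uses $\bigo(\eps^{-2}\ln(\delta^{-1})+\ln n)$ bits, for relative accuracy $\eps$, failure probability $\delta$ and universe size $n$. This is optimal up to a constant factor. The present work determines that factor for expected space. Let $z$ be the two-sided Gaussian quantile of $\delta$, and let $\kappa=1.98016\ldots$ be the Fisher--Shannon constant of Pettie and Wang. We give an explicit estimator with expected space $(\kappa+o(1))z^2\eps^{-2}+\bigo(\ln n)$, seed included, as $\eps\to0$ and uniformly in $\delta\le1/2$. We prove that no history-independent mergeable estimator has a smaller constant, even with a random oracle. The proof also establishes the conjecture of Pettie and Wang that $\kappa$ is the optimal ratio of entropy to Fisher information for all mergeable sketches, which was known for linearizable ones. For worst-case space the construction needs at most $4.92\,\eps^{-2}\ln(\delta^{-1})+\bigo(\ln(n/\delta))$ bits. The leading constant of this bound is within a factor $1.25$ of the optimum.
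\end{abstract}

\section{Introduction}
The study of small-space algorithms for counting distinct elements began with Flajolet and Martin~\cite{fm}, who assumed access to a fully random hash function. If $A\subseteq[n]$ is the set of elements in a stream, the goal is an estimate $Y$ with
\begin{equation}\label{eq:goal}
\prob\bigl(\bigl|Y-\size A\bigr|\le\eps\size A\bigr)\ge1-\delta
\end{equation}
for every $A$. Algorithms that pay for their own randomness were developed by Alon et al.~\cite{ams}, Bar-Yossef et al.~\cite{bjkst}, Kane et al.~\cite{knw} and B\l{}asiok~\cite{blasiok}. The last of these uses $\bigo(\eps^{-2}\ln(\delta^{-1})+\ln n)$ bits, which is the optimal order~\cite{ams,jw}.

Karayel~\cite{karayel} achieved the same bound with a \emph{history-independent, mergeable} sketch. Given the seed, the state is a function $\tau(A)$ of the set alone, and
\begin{equation}\label{eq:merge}
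\mathrm{merge}(\tau(A),\tau(B))=\tau(A\cup B).
\end{equation}
Below, \emph{mergeable} always refers to this property. Karayel did not optimize the coefficient of $\eps^{-2}\ln(\delta^{-1})$, and in his analysis it exceeds $10^{10}$.

Leading constants have been studied in the random oracle model. Pettie and Wang~\cite{pw} showed that a compressed Flajolet--Martin sketch reaches relative variance $1/m$ with about $\kappa m$ bits, where $\kappa=1.98016\ldots$. They proved this optimal for a subclass of the mergeable sketches, the \emph{linearizable} ones, and conjectured that it is optimal for all of them (see also~\cite{pwy}). For sketches with a hard size limit, Jiang, Wang and Yao~\cite{jwy} recently found the constant $\kappa^*=2.45926\ldots$. Their lower bound is also for linearizable sketches.

\begin{table}[h]
\centering\small
\begin{tabular}{llll}
\toprule
Year, Author & Space in bits & Oracle & Constant optimal among\\
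\midrule
2023, Karayel & $\bigo(M+\ln n)$, worst case & No & ---\\
2021, Pettie and Wang & $(\kappa+o(1))m$, variable length & Yes & linearizable sketches\\
2026, Jiang et al. & $(\kappa^*+o(1))m$, worst case & Yes & linearizable sketches\\
This work & $(\kappa+o(1))M+\bigo(\ln n)$, expected & No & all mergeable sketches\\
This work & $(\kappa^*+o(1))M+\bigo(\ln n)$, worst case & No & ---\\
\bottomrule
\end{tabular}
\caption{Mergeable cardinality estimators. Rows with $M$ guarantee Eq.~\ref{eq:goal}. Rows with $m$ guarantee relative variance, or inverse Fisher information, $1/m$.}
\label{tab:algorithms}
\end{table}

To state the new results, let $z$ be such that a standard Gaussian exceeds $z$ in absolute value with probability $\delta$, and put
\[
M:=z^2\eps^{-2}\le2\eps^{-2}\ln(\delta^{-1}).
\]
The following hold as $\eps\to0$, uniformly in $\delta\le1/2$ (see Table~\ref{tab:algorithms}).
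\begin{itemize}
\item There are explicit mergeable estimators with expected space $(\kappa+o(1))M+\bigo(\ln n)$, and with worst-case space $(\kappa^*+o(1))M+\bigo(\ln n)$. Both retain Karayel's worst-case bound (Theorem~\ref{th:final}).
\item Every mergeable estimator needs expected space $(\kappa-o(1))M$ when $n/M\to\infty$ (Theorem~\ref{th:lower}). Some condition on $n$ is necessary, because $n$ bits store the set exactly.
\item The entropy--information bound of Pettie and Wang holds without linearizability (Theorem~\ref{th:fish}).
\end{itemize}
Thus the constant for expected space is settled. The constant for worst-case space is not: we only show that it lies in $[\kappa,\kappa^*]$.

Section~\ref{sec:background} explains the ideas and their origins. Section~\ref{sec:info} proves the new inequalities for general sketches. Sections~\ref{sec:prg} to~\ref{sec:ext} contain the construction and do not depend on Section~\ref{sec:info}. Optimality is proved in Section~\ref{sec:opt}, followed by remarks on runtime and open questions.

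\section{Background\label{sec:background}}
The Flajolet--Martin sketch, known as PCSA, consists of cells. Each cell is a random subset of the universe, and the sketch records whether $A$ meets it. A cell that is missed with probability $e^{-t}$ is said to have \emph{load} $t$. It has entropy $h(e^{-t})$, where $h$ is the binary entropy, and Fisher information $t^2/(e^t-1)$ about $\ln\size A$. If the loads form a fine geometric progression, both quantities are integrated against $dt/t$. The ratio of the two integrals, in bits, is $\kappa$~\cite{pw}. Compression of PCSA had earlier been studied experimentally~\cite{sm,lang}.

The construction in this work uses this table of cells. It enforces a size limit with Karayel's device, a cut-off level that rises exactly when the table becomes too expensive. Combining a budget-driven cut-off with PCSA, and the resulting constant $\kappa^*$, are due to Jiang et al.~\cite{jwy}. Drawing seeds from an expander walk follows B\l{}asiok and Karayel. The new part of the upper bound is to obtain the exact Gaussian tail, for all $\delta$, from a seed of only $o(M)+\bigo(\ln n)$ bits. Taking a median would lose a constant factor. We therefore add up the statistics of many small tables and control the moment generating function of the sum.

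The lower bound is the main contribution. In a linearizable sketch the cells can be ordered so that each is either forced by earlier cells or reveals a fresh independent bit. Entropy and information then split into sums over cells. General sketches have no such order. An example is the sketch that records the connected components of a set of edges.

We instead compare both quantities with a third one, the rate $r$ at which new elements change the state. This rate is familiar from martingale estimators~\cite{cohen,ting}. The entropy is bounded from below in terms of $r$ by semigroup interpolation, a technique used for logarithmic Sobolev inequalities on Poisson space~\cite{wu}. To bound the information from above, we generate the state by a process in which each element has its own clock, and we steer the clocks so that the process reveals little. This is a quadratic control problem with a fuel constraint. Such problems are connected to branching processes~\cite{mckean,schied}. A covering inequality for the branching process (Lemma~\ref{le:cover}) then shows that a single PCSA cell is the extreme case.

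\section{Notation and Preliminaries}
We write $[n]=\{0,\ldots,n-1\}$, $\ld$ for the binary logarithm and $[P]$ for the indicator of $P$. Entropies are measured in nats and space in bits. Put
\begin{align*}
H_0&:=\int_0^\infty h(e^{-t})\frac{dt}t=1+\sum_{k\ge2}\frac{\ln k}{k(k-1)},&
I(T)&:=\int_0^T\frac{t\,dt}{e^t-1},\\
G(T)&:=\int_0^Th\bigl(\min(\tfrac12,1-e^{-t})\bigr)\frac{dt}t,&
I_0&:=I(\infty)=\frac{\pi^2}6.
\end{align*}
The series follows by expanding $\ln(1-e^{-t})$ and using Frullani's integral. The constants of~\cite{pw} and~\cite{jwy} are
\[
\kappa=\frac{H_0}{I_0\ln2},\qquad \kappa^*=\min_T\frac{G(T)}{I(T)\ln2},
\]
and the minimum is attained near $T=3.36$.

Let $\phi(K)$ be the probability that the square of a standard Gaussian exceeds $K$, so that $\phi(z^2)=\delta$. The function $\phi$ is decreasing and convex, $e^{K/2}\phi(K)$ is decreasing, and $\ln\phi(K)\sim-K/2$ as $K\to\infty$. We assume $n\ge3$ and $\delta\le1/2$ throughout. Hence $z^2>0.45$ and $z^2=\Theta(\ln(\delta^{-1}))$.

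A \emph{union map} on a finite set $U$ is a function $\tau$ on its subsets such that $\tau(A)$ and $\tau(B)$ determine $\tau(A\cup B)$. An element $x$ is \emph{free} for $A$ if $\tau(A\cup\{x\})\ne\tau(A)$. This property depends only on $x$ and $\tau(A)$. If $x$ is not free for $A$, then merging with $\tau(B)$ shows that it is not free for $A\cup B$. Adding elements one at a time gives
\begin{equation}\label{eq:closure}
A\subseteq B\text{ and no element of $B$ is free for }A\quad\Longrightarrow\quad\tau(B)=\tau(A).
\end{equation}

A \emph{mergeable $(\eps,\delta)$-estimator} consists of a random seed $\omega$, a union map $\tau_\omega$ from subsets of $[n]$ to bit strings, and an estimate $Y$ computed from $\omega$ and $\tau_\omega(A)$ that satisfies Eq.~\ref{eq:goal} for every $A$. A state for the empty set can always be added at the cost of one bit. Space means the length of the stored data; scratch memory used within an operation is not counted. Expected space is the maximum over $A$ of the expectation over $\omega$. The upper bounds count the seed and the lower bound does not. An estimator is \emph{explicit} if its operations take time polynomial in $M$ and $\ln n$.

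We use Karayel's result as a subroutine, at low accuracy.
\begin{theorem}[{Karayel~\cite[Lem.~6.1, Thm.~7.1]{karayel}}]\label{th:karayel}
There is an explicit mergeable $(\eps,\delta)$-estimator with worst-case space $\bigo(\eps^{-2}\ln(\delta^{-1})+\ln n)$.
\end{theorem}

\section{Entropy and information estimates for Union Maps\label{sec:info}}
Fix a union map $\tau$ on $U$ and rates $p_x>0$. Let the $E_x$ be independent exponential variables with rates $p_x$, and let $A_s:=\{x:E_x\le s\}$. Write $H(s)$ for the entropy of $\tau(A_s)$ and $F(s)$ for its Fisher information with respect to $\ln s$. Put
\[
r(s):=\sum_xp_x\prob(x\text{ is free for }A_s),\qquad
\gen f(A):=\sum_xp_x\bigl(f(A\cup\{x\})-f(A)\bigr).
\]
The function $r$ is non-increasing, and $\gen$ is the generator of the Markov chain $A_s$.

\subsection{Entropy}
\begin{lemma}\label{le:entropy}
$\displaystyle H(s)\ge s\sum_{k\ge1}\frac1k\int_0^1r\bigl((1+(k-1)\theta)s\bigr)\,d\theta$.
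\end{lemma}
\begin{proof}
For $0\le t\le s$ let $\pi_t^A$ be the law of $\tau(A\cup A'_{s-t})$, where $A'$ is an independent copy of the chain. Let $\Phi(t)$ be the expected entropy of $\pi_t^{A_t}$. Then $\Phi$ is continuous, $\Phi(0)=H(s)$ and $\Phi(s)=0$.

For $t<s$ we have $\partial_t\pi_t=-\gen\pi_t$, and the support of $\pi_t^A$ contains that of $\pi_t^{A\cup\{x\}}$. For fixed $A$, the $t$-derivative of the entropy of $\pi_t^A$ is
\[
\sum_xp_x\sum_\sigma\bigl(\pi_t^{A\cup\{x\}}(\sigma)-\pi_t^A(\sigma)\bigr)\ln\pi_t^A(\sigma).
\]
Adding the result of applying $\gen$ to this entropy gives
\[
-\Phi'(t)=\expect\sum_xp_x\,D\bigl(\pi_t^{A_t\cup\{x\}}\,\big\|\,\pi_t^{A_t}\bigr),
\]
where $D$ is the Kullback--Leibler divergence.

Let $P_x$ be the probability, given $A_t$, that $x$ is free for $A_t\cup A'_{s-t}$. The first law in the divergence is supported on states for which $x$ is not free. So the divergence is at least $-\ln(1-P_x)=\sum_kP_x^k/k$.

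Now $P_x^k$ is the conditional probability that $x$ is free for each of $k$ independent continuations of $A_t$. This happens whenever $x$ is free for their union, which is distributed as $A_{t+k(s-t)}$. Therefore
\[
-\Phi'(t)\ge\sum_{k\ge1}\frac1k\,r\bigl(t+k(s-t)\bigr).
\]
Integrate and substitute $t=(1-\theta)s$.
\end{proof}

\begin{lemma}\label{le:window}
If $H(s)\le\bar H$ on $[a,a']$, then $r(s)\le\bar H/s$ on this interval and
\[
H_0\int_a^{a'}r(s)\,ds\le\bar H\bigl(\ln(a'/a)+\bigo(1)\bigr).
\]
The same holds if $H$ and $r$ are averaged over a random union map.
\end{lemma}
\begin{proof}
Lemma~\ref{le:entropy} is linear in $H$ and $r$, so it survives averaging. Its term $k=1$ gives the first claim. For $\chi=1+(k-1)\theta\in[1,k]$ it follows that
\[
\int_a^{a'}r(\chi s)\,ds=\frac1\chi\int_{\chi a}^{\chi a'}r\ge\frac1\chi\Bigl(\int_a^{a'}r-\bar H\ln k\Bigr).
\]
Integrate Lemma~\ref{le:entropy} against $ds/s$. The integral $\int_0^1d\theta/\chi$ equals $1$ for $k=1$ and $\ln k/(k-1)$ otherwise. The claim follows since $\sum_{k\ge2}(\ln k)^2/(k(k-1))$ converges.
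\end{proof}

\subsection{A covering inequality}
Let $V$ be a finite set. Assign rates $\nu(S)\ge0$ to its subsets so that the sets of positive rate cover $V$. For $Z\subseteq V$, let $\Gamma(Z)$ be the expected time until $Z$ is covered when the sets $S$ arrive as independent Poisson processes with these rates.

Now let pairs $(x,S)$ arrive independently at rates $p_x\nu(S)$. For $v\in V$, let $A_s^v$ consist of those $x$ for which a pair $(x,S)$ with $v\in S$ has arrived by time $s$.

\begin{lemma}[Covering Inequality]\label{le:cover}
Let $\mathcal D$ be a family of subsets of $U$ that is closed under taking subsets, with $U\notin\mathcal D$. For every $A\subseteq U$,
\[
\int_0^\infty\prob(\exists v:A\cup A_s^v\in\mathcal D)\,ds\le\Gamma(V)\int_0^\infty\prob(A\cup A_s\in\mathcal D)\,ds.
\]
\end{lemma}
\begin{proof}
Call the left side $\Psi(A)$. It is finite, and $\Psi(U)=0$. Let $V_s:=\{v:A\cup A_s^v\in\mathcal D\}$. Call $x$ \emph{fatal} at time $s$ if $V_s\neq\emptyset$ but $A\cup A_s^v\cup\{x\}\notin\mathcal D$ for all $v$. Then
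\[
-\gen\Psi(A)=\int_0^\infty\expect\sum_{x\text{ fatal at }s}p_x\,ds.
\]
The arrival of $(x,S)$ with $x$ fatal turns $V_s$ into $V_s\setminus S$. Any other arrival can only shrink $V_s$, and $\Gamma$ is monotone. Conditioning on the first arrival in the definition of $\Gamma$ shows that
\[
\sum_S\nu(S)\bigl(\Gamma(Z)-\Gamma(Z\setminus S)\bigr)=1\qquad\text{for }Z\ne\emptyset.
\]
Hence $-\frac d{ds}\expect\Gamma(V_s)\ge\expect\sum_{x\text{ fatal at }s}p_x$. Integration gives
\[
-\gen\Psi(A)\le\Gamma(V_0)=\Gamma(V)[A\in\mathcal D].
\]
This holds for every $A$, and $\Psi(A)=\int_0^\infty\expect(-\gen\Psi)(A\cup A_s)\,ds$.
\end{proof}

We apply the lemma to a branching process. Fix $0<\gamma<1$ and $s>0$. A particle carries a subset of $U$, to which it adds each element $y$ at rate $sp_y$. At time $\theta$ it splits at rate $1/(1-\theta)$ into two copies, which continue independently.

For $\theta\le1-\gamma$, start one particle with the set $A$ at time $\theta$. Let $u_x(A,\theta)$ be the probability that $x$ is free for the set of at least one particle at time $1-\gamma$. For $\theta>1-\gamma$, put $u_x(A,\theta):=[x\text{ is free for }A]$. The function $u_x$ is continuous in $\theta$ and non-increasing in $A$. It satisfies the backward equation
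\begin{equation}\label{eq:kpp}
\partial_\theta u_x+s\gen u_x+\frac{u_x-u_x^2}{1-\theta}=0\qquad(\theta<1-\gamma).
\end{equation}
Define $\Xi(A,s):=s\sum_xp_xu_x(A,0)$, keeping in mind that $u_x$ depends on $s$.

\begin{lemma}\label{le:xi}
For every $a\ge0$: $\displaystyle\int_0^\infty\expect\Xi(A_a,s)\frac{ds}s\le\frac{I_0}{(1-\gamma)^2}\int_a^\infty r(s)\,ds$.
\end{lemma}
\begin{proof}
Condition on the genealogical tree. It is finite almost surely, and its law does not depend on $s$. Let $V$ be its set of leaves. Let $\nu(S)$ be the total length of the part of the tree whose set of descendant leaves is exactly $S$. The sets at the leaves are then distributed as $(A\cup A_s^v)_{v\in V}$. Apply Lemma~\ref{le:cover} to the family of sets for which $x$ is free, and average over the tree:
\[
\int_0^\infty u_x(A,0)\,ds\le\expect\Gamma(V)\int_0^\infty\prob(x\text{ is free for }A\cup A'_s)\,ds.
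\]
Multiply by $p_x$, sum over $x$ and average over $A=A_a$. The integrals on the right add up to $\int_a^\infty r$.

It remains to bound $\expect\Gamma(V)$. Consider a universe with one element, of rate $1$, that is free only for $\emptyset$. Let $u(\theta)$ be the corresponding function at $A=\emptyset$. Then $u(0)$ is the probability that $V$ is not covered at time $s$, so $\expect\Gamma(V)=\int_0^\infty u(0)\,ds$. Here $\gen u=-u$. By Eq.~\ref{eq:kpp}, the function $\zeta=(1-\theta)/u$ solves $\zeta'=-s\zeta-1$ with $\zeta(1-\gamma)=\gamma$. Thus $\zeta(0)\ge(e^{(1-\gamma)s}-1)/s$, and
\[
\expect\Gamma(V)\le\int_0^\infty\frac{s\,ds}{e^{(1-\gamma)s}-1}=\frac{I_0}{(1-\gamma)^2}.\qedhere
\]
\end{proof}

\subsection{Information}
The quantity $\Xi$ bounds what the state reveals about a small change of $s$.

\begin{lemma}\label{le:control}
Fix $A$, $s$ and $\gamma$. There are laws $(Q_\beta)_{\beta\ge0}$ of a set-valued path $(B_\theta)_{0\le\theta\le1}$, and a bounded function $K\ge0$ of the path, with the following properties.
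\begin{enumerate}
\item[(i)] Under $Q_\beta$, the state $\tau(B_1)$ has the law of $\tau(A\cup A_{s(1+\beta)})$.
\item[(ii)] For $\ell_\beta:=dQ_\beta/dQ_0$, the function $\beta\mapsto\ln\ell_\beta+K\beta^2/2$ is convex. The Fisher information of the family at $\beta=0$ is $\expect_{Q_0}K$.
\item[(iii)] $\expect_{Q_\beta}K\le(1+\beta/\gamma)\,\Xi(A,s)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Put $y_x:=u_x/(1-\theta)$. For an increasing path with $B_0=A$, define $\xi_x$ and $\alpha_x$ by
\[
\xi_x(0)=1,\qquad-\xi_x'(\theta)=\alpha_x(\theta):=y_x(B_{\theta-},\theta)\,\xi_x(\theta).
\]
These depend on the past of the path and not on $\beta$. Clearly $0\le\xi_x\le1$, so $\alpha_x\le1/\gamma$ up to time $1-\gamma$. After that time, $\alpha_x=\xi_x/(1-\theta)$ is constant while $x$ is free, and $\alpha_x=0$ once it is not. Hence $0\le\alpha_x\le1/\gamma$ throughout, and $\xi_x(1)=0$ whenever $x$ is free for $B_1$.

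Define $Q_\beta$ by letting $x\notin A$ join the path when its clock
\[
s\bigl(\theta+\beta(1-\xi_x(\theta))\bigr)
\]
reaches $E_x$. By memorylessness, $x$ joins at rate $sp_x(1+\beta\alpha_x(\theta))$.

(i) No clock exceeds $s(1+\beta)$, so $B_1\subseteq A\cup A_{s(1+\beta)}$. If $x$ is free for $B_1$, then $x\notin B_1$ although its clock has reached $s(1+\beta)$. So $x\notin A\cup A_{s(1+\beta)}$. Now apply Eq.~\ref{eq:closure}.

(ii) Suppose the elements $x_j$ join at the times $\theta_j$, and write $\alpha_j:=\alpha_{x_j}(\theta_j)$. From the jump rates,
\[
\ell_\beta=e^{-\beta\Lambda}\prod_j(1+\beta\alpha_j),\qquad\text{where }\Lambda=s\int_0^1\sum_{x\notin B_\theta}p_x\alpha_x(\theta)\,d\theta.
\]
Let $K:=\sum_j\alpha_j^2$. Then $\partial_\beta^2\ln\ell_\beta\ge-K$, with equality at $\beta=0$. The number of jumps, the $\alpha_j$ and $\Lambda$ are bounded, so we may differentiate under the expectation. Both claims follow.

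(iii) We have $\partial_\theta y_x+s\gen y_x\le y_x^2$. Before time $1-\gamma$ this is Eq.~\ref{eq:kpp}, with equality. Afterwards it follows from $\partial_\theta y_x=y_x^2$ and $\gen y_x\le0$.

Under $Q_\beta$ all jump rates are at least those under $Q_0$, and jumps cannot increase $y_x$. So the drift of
\[
y_x(B_\theta,\theta)\,\xi_x(\theta)^2+\int_0^\theta\alpha_x^2
\]
is at most $y_x^2\xi_x^2-2y_x\xi_x\alpha_x+\alpha_x^2=0$. Letting $\theta\to1$ gives $\expect_{Q_\beta}\int_0^1\alpha_x^2\le u_x(A,0)$. Finally,
\[
\expect_{Q_\beta}K\le\sum_xsp_x\expect_{Q_\beta}\int_0^1(1+\beta\alpha_x)\alpha_x^2\,d\theta\le(1+\beta/\gamma)\,\Xi(A,s).\qedhere
\]
\end{proof}

\begin{theorem}[Entropy versus Fisher Information]\label{th:fish}
For every union map and all rates,
\[
\frac1{I_0}\int_0^\infty F(s)\frac{ds}s\;\le\;\int_0^\infty r(s)\,ds\;\le\;\frac1{H_0}\int_0^\infty H(s)\frac{ds}s .
\]
Moreover, if $H(s)\le\bar H$ on $[a,a']$, then, with an absolute implied constant,
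\[
\int_a^{a'}\Bigl(1-\frac as\Bigr)e^{-s/a'}F(s)\frac{ds}s\le\frac{I_0}{H_0}\bar H\ln\frac{a'}a+\bigo(\bar H+1).
\]
\end{theorem}
\begin{proof}
Draw $A=A_a$ and then the path from Lemma~\ref{le:control}. The state $\tau(B_1)$ has the law of $\tau(A_{a+s(1+\beta)})$, and taking a function of the outcome cannot increase Fisher information. Hence $(s/(a+s))^2F(a+s)\le\expect\Xi(A_a,s)$. Lemma~\ref{le:xi} with $\gamma\to0$ gives
\begin{equation}\label{eq:fisher}
\int_a^\infty\Bigl(1-\frac as\Bigr)F(s)\frac{ds}s\le I_0\int_a^\infty r(s)\,ds.
\end{equation}
The case $a=0$ is the first inequality. The second follows by integrating Lemma~\ref{le:entropy} against $ds/s$.

For the last claim, add to $U$ an element of rate $1/a'$ that sends the sketch to a new absorbing state. The new Fisher information is at least $e^{-s/a'}F(s)$. The new rate function is $e^{-s/a'}(r(s)+1/a')$. Since $r(s)\le\bar H/a'$ for $s\ge a'$, its integral over $[a,\infty)$ is at most $\int_a^{a'}r+\bar H+1$. Apply Eq.~\ref{eq:fisher} to the new map and Lemma~\ref{le:window} to the old one.
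\end{proof}

PCSA has equality in both of the first two inequalities. In the last one, the weight integrates against $ds/s$ to at least $\ln(a'/a)-2$. So a mergeable sketch with information at least $m\ge1$ on $[a,a']$ needs $(\kappa-o(1))m$ bits of entropy as $a'/a\to\infty$. This is the bound conjectured by Pettie and Wang; in their terminology, $U$ is the set of cells and $p_x$ is the area of a cell.

Fisher information does not capture the dependence on $\delta$. For that we use the following variant of a bound of Stein and Wald~\cite{sw} on sequential confidence intervals. It is proved in Appendix~\ref{apx:interval}.

\begin{lemma}\label{le:interval}
Let $(Q_\beta)_{0\le\beta\le\beta_0}$ have positive densities $\ell_\beta$. Let $K\ge0$ be a function of the outcome such that $\ln\ell_\beta+K\beta^2/2$ is convex in $\beta$ and $\expect_{Q_\beta}K\le\bar K$ for all $\beta$. If an estimator $\hat\beta$ satisfies $Q_\beta(\size{\hat\beta-\beta}>d)\le\delta'$ for all $\beta$, then
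\[
\delta'\ge(1-o(1))\,\phi\bigl((1+o(1))d^2\bar K+o(1)\bigr).
\]
The error terms depend only on $\beta_0/d$ and vanish as $\beta_0/d\to\infty$.
\end{lemma}

\section{Explicit Pseudo-random Constructions\label{sec:prg}}
\subsection{Expander walks}
A $\lambda$-expander is a regular undirected graph whose transition matrix has norm at most $\lambda$ on the functions of mean zero. Strongly explicit $\lambda$-expanders of degree polynomial in $\lambda^{-1}$ exist on any number of vertices~\cite{mrsv}. A walk with $l$ vertices on a vertex set $V$ is thus described by $\ld\size V+\bigo(l\ln(\lambda^{-1}))$ bits. The next estimate uses the standard matrix decomposition~\cite[Ch.~4]{vadhan}.

\begin{lemma}\label{le:walk}
Let $f:V\to[0,C]$ have mean $\mu$. A random walk on a $\lambda$-expander, started at a uniform vertex, satisfies
\[
\Bigl|\expect\prod_{i\in[l]}f(v_i)-\mu^l\Bigr|\le(\mu+\lambda C)^l-\mu^l.
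\]
\end{lemma}
\begin{proof}
Work in $L^2$ of the uniform measure. Write the transition matrix as $\Pi+R$, where $\Pi$ projects on the constants and $\|R\|\le\lambda$. Let $S$ be multiplication by $\sqrt f$. The expectation equals $\langle\sqrt f,(S\Pi S+SRS)^{l-1}\sqrt f\rangle$. We have $\|\sqrt f\|^2=\|S\Pi S\|=\mu$ and $\|SRS\|\le\lambda C$. On expanding the power, the term without $R$ is $\mu^l$. The other terms sum to at most $\mu((\mu+\lambda C)^{l-1}-\mu^{l-1})$ in absolute value.
\end{proof}

\subsection{Pseudo-random cells}
A \emph{program of width $W$} reads its input once, in order, has at most $W$ states after each symbol, and finally accepts or rejects. Consider inputs of $d$ symbols of $k$ bits each. The generator of Impagliazzo, Nisan and Wigderson~\cite{inw} preserves the acceptance probability of every such program up to an error $\rho$. Its seed has $k+\bigo(\ln d\cdot\ln(dW/\rho))$ bits, and each symbol is computable in time polynomial in the seed length. We combine it with hashing into buckets, as is done in generators for combinatorial rectangles~\cite{aswz,lu}.

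\begin{lemma}\label{le:cells}
Let $p_i>0$ for $i\in[d]$, let $W\ge d$ and let $0<\rho<1/2$. There are explicit random sets $C_i\subseteq[n]$, generated from $\bigo(\ln n+\ln^2(W/\rho))$ bits, with the following property. For every $A$, a program of width $W$ accepts the bits $Z_i=[A\cap C_i\neq\emptyset]$ with the same probability, up to an error $\rho$, as independent bits with $\prob(Z_i=0)=e^{-\size Ap_i}$.
\end{lemma}
We call the latter distribution \emph{ideal}.
\begin{proof}
Let $N=\size A$ and $\rho'=\rho/(4d)$. Let $R\ge n/\rho'$ and $R'\ge(\rho')^{-3}$ be the smallest such powers of two. Draw pairwise independent hash functions $f:[n]\to[R']$ and $f_{i,v}:[n]\to[R]$ for $i\in[d]$ and $v\in[R']$. Let $\pi_i\in[0,1]$ be a multiple of $1/R$ within $1/R$ of $1-e^{-p_i}$. Put
\[
C_i:=\{x:f_{i,f(x)}(x)<\pi_iR\}.
\]

Suppose first that all these functions are drawn independently. Given $f$, the bits $Z_i$ are then independent. Let $e_i:=\size{\prob(Z_i=0\mid f)-(1-\pi_i)^N}$. We claim that $\expect e_i\le\rho'$.

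If $N\pi_i\ge1/\rho'$, Chebyshev's inequality bounds both probabilities by $\rho'$. Otherwise, let $N_v$ be the number of elements of $A$ in bucket $v$. By the Bonferroni inequalities, the probability that they all avoid $C_i$ is within $\binom{N_v}2\pi_i^2$ of $(1-\pi_i)^{N_v}$. Summing over buckets and averaging over $f$ gives $\expect e_i\le(N\pi_i)^2/R'\le\rho'$.

Also $\size{(1-\pi_i)^N-e^{-Np_i}}\le\rho'$. So the bits are within total variation distance $2d\rho'=\rho/2$ of ideal.

For fixed $f$, a program of width $W$ on the bits $Z_i$ becomes a program of width $2W$ on the $dR'$ seeds of the $f_{i,v}$. Each of these seeds has $\bigo(\ln(n/\rho'))$ bits. Generate them using~\cite{inw} with error $\rho/2$.
\end{proof}

\section{The Algorithm\label{sec:alg}}
Fix constants $T\ge1$ and $0<\eta\le1$. In this section $\eps$ is sufficiently small in terms of $T$ and $\eta$. Asymptotic notation refers to $\eps\to0$. It is uniform in $n$, $\delta$ and $A$, but may depend on $T$ and $\eta$. Define
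\begin{align*}
g&:=\ceil{\ln(\eps^{-1})},& L&:=g+\ceil{\ln\ln n},& \rho&:=\exp(-g^3L),\\
b&:=\ceil{L/\eps},& l&:=\ceil{\frac{(1+\eta)M}{g\,b\,I(T)}},& J&:=\ceil{g\ln n}+g^2+2,
\end{align*}
and, for $k\in[J]$,
\[
p_k:=Te^{-k/g},\qquad a_k:=\frac1g\ceil{\frac{gp_k}{1-e^{-p_k}}},\qquad w_k:=\frac1g\max\bigl(0,\ceil{-g\ln(e^{p_k}-1)}\bigr).
\]
Note that $1\le a_k\le T+2$ and $0\le w_k\le(k+1)/g$.

The sketch has $l$ bit tables, each with $J$ rows and $b$ columns. The cells in row $j$ have rate $p_j$. The cells of one table come from Lemma~\ref{le:cells}, with error $\rho$ and width $W:=\ceil{T+3}bJ^2$. Since $\ln W=\bigo(L)$, one table needs a seed of $\bigo(\ln n+g^6L^2)$ bits. The $l$ seeds are the vertices of a random walk on a $\rho$-expander. Write $C_i[j,u]$ for the cells of table $i$.

The weight of a table $Z$ at cut-off level $q$, and the budget per column, are
\[
\wt(Z,q):=\sum_{j=q}^{J-1}w_{j-q}\sum_{u\in[b]}Z[j,u],\qquad w^*:=1+\sum_{k\in[J]}w_k(1-e^{-p_k}).
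\]

Alongside the tables we maintain an independent copy of the estimator from Theorem~\ref{th:karayel}, with accuracy $1/(2g)$ and failure probability $\delta/g$. Let $c$ be its output, clamped to $[1,n]$. Algorithm~\ref{alg:main} lists the operations on the tables.

\begin{algorithm}[h]
\begin{tabbing}
\quad\=\quad\=\kill
\textbf{function} $\mathrm{compress}(Z,q)$\\
\>\textbf{while} $\wt(Z,q)>bw^*$\\
\>\>fill row $q$ of $Z$ with ones; $q\gets q+1$\\
\>\textbf{return} $(Z,q)$\\[4pt]
\textbf{function} $\mathrm{single}(x)$\\
\>$Z_i[j,u]\gets[x\in C_i[j,u]]$ \textbf{for} $i\in[l],\ j\in[J],\ u\in[b]$\\
\>\textbf{return} $(\mathrm{compress}(Z_i,0))_{i\in[l]}$\\[4pt]
\textbf{function} $\mathrm{merge}((Z_i,q_i)_{i},(Z'_i,q'_i)_{i})$\\
\>\textbf{return} $(\mathrm{compress}(Z_i\vee Z_i',\max(q_i,q_i')))_{i\in[l]}$\\[4pt]
\textbf{function} $\mathrm{estimate}((Z_i,q_i)_i,\,c)$\\
\>$j_0\gets\ceil{g\ln c}+1$\\
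\>$X\gets\sum_{i\in[l]}\sum_{k\in[g^2]}\sum_{u\in[b]}a_kZ_i[j_0+k,u]$\\
\>let $f(y):=lb\sum_{k\in[g^2]}a_k(1-\exp(-yp_{j_0+k}))$\\
\>\textbf{return} the $y\in[0,n]$ that minimizes $\size{f(y)-X}$
\end{tabbing}
\caption{Operations on the tables}\label{alg:main}
\end{algorithm}

\subsection{History-Independence}
Fix a table with cells $C[j,u]$. Let $Z(A)[j,u]:=[A\cap C[j,u]\neq\emptyset]$. Let $q(A)$ be the least $q\ge0$ with $\wt(Z(A),q)\le bw^*$; it is at most $J$.

\begin{lemma}\label{le:hist}
After any execution on the set $A$, the cut-off level is $q(A)$, and the table equals $Z(A)$ with the rows $j<q(A)$ filled with ones. In particular, Eq.~\ref{eq:merge} holds.
\end{lemma}
\begin{proof}
The value $\wt(Z,q)$ depends only on the rows $j\ge q$. So compress returns the stated result if it starts at some $q\le q(A)$, with these rows equal to those of $Z(A)$ and the others filled with ones. This covers single. For merge, we have $Z(A\cup B)=Z(A)\vee Z(B)$. As the weights are non-negative, $\max(q(A),q(B))\le q(A\cup B)$.
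\end{proof}

\subsection{Overall Proof}
\begin{theorem}\label{th:overall}
The construction is a mergeable $(\eps,\delta)$-estimator. Its worst-case and expected space are at most
\[
(1+\eta+o(1))\frac{G(T)}{I(T)\ln2}M+\bigo(\ln n)\quad\text{and}\quad(1+\eta+o(1))\frac{H_0}{I(T)\ln2}M+\bigo(\ln n),
\]
respectively.
\end{theorem}
The proof takes the rest of this section. Fix $A\neq\emptyset$, and put $N:=\size A$ and $q_{\max}:=\ceil{g\ln N}$. Call $c$ \emph{good} if $\size{\ln(c/N)}\le1/g$. This fails with probability at most $\delta/g$, and $c$ is independent of the tables. For correctness it therefore suffices to bound the failure probability by $(1-1/g)\delta$ for each fixed good $c$. That is Lemma~\ref{le:accuracy}. The space bounds are proved in Subsection~\ref{sec:space}.

\subsection{Cut-off Level}
\begin{lemma}\label{le:cut}
For each table, $\prob(q(A)>q_{\max})\le2\rho$.
\end{lemma}
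\begin{proof}
The event implies $\wt(Z(A),q_{\max})>bw^*$. A program of width $W$ can test this, because the partial sums are multiples of $1/g$ and are at most $bJ^2/g$. So it suffices to bound the ideal probability by $\rho$.

Ideally, a bit in row $q_{\max}+k$ is set with probability at most $1-e^{-p_k}$. For $0<\theta\le1/2$, the inequality $e^x-1\le x+x^2e^x$ gives
\begin{align*}
\ln\expect e^{\theta\wt(Z,q_{\max})}&\le b\sum_k(1-e^{-p_k})(e^{\theta w_k}-1)\\
&\le b\theta(w^*-1)+b\theta^2\sum_kp_kw_k^2e^{w_k/2}.
\end{align*}
The last sum is $\bigo(g)$. Take $\theta$ to be a small constant multiple of $1/g$. Markov's inequality then bounds the probability by $\exp(-\Omega(b/g))$. This is at most $\rho$, since $b\ge L/\eps$ and $\eps g^4\to0$.
\end{proof}

\subsection{Accuracy}
Fix a good $c$. Then $j_0\ge q_{\max}$, and the loads $t_k:=Np_{j_0+k}$ lie between $e^{-3/g}p_k$ and $p_k$. Let $X'$ be the value that $X$ would have for $l$ independent ideal tables without cut-off. Then $\expect X'=f(N)$. Its variance is
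\[
\sigma^2=lb\sum_{k\in[g^2]}a_k^2e^{-t_k}(1-e^{-t_k})=(1+o(1))\,lb\sum_{k\in[g^2]}\frac{p_k^2}{e^{p_k}-1}=(1+o(1))\,lbg\,I(T),
\]
where the last step compares a Riemann sum in $\ln t$ with its integral. In the same way, for $\size{y-N}\le\eps N$,
\[
Nf'(y)=lb\sum_{k\in[g^2]}a_kt_ke^{-t_ky/N}=(1+o(1))\sigma^2.
\]
Put $v:=\eps\sigma$. The choice of $l$ gives $v^2\ge(1+\eta/2)z^2$. The estimate can fail only if
\begin{equation}\label{eq:fail}
\size{X-f(N)}\ge(1-o(1))\,v\sigma.
\end{equation}

\begin{lemma}\label{le:mgf}
For real $\theta=\bigo(\eps)$,
\[
\ln\expect e^{\theta(X'-f(N))}=(1+o(1))\frac{\theta^2\sigma^2}2
\qquad\text{and}\qquad
\Bigl|\frac{\expect e^{\theta X}}{\expect e^{\theta X'}}-1\Bigr|\le e^{o(v^2)}-1.
\]
\end{lemma}
\begin{proof}
The first claim follows from Taylor's theorem, since $X'$ is a sum of independent terms bounded by $T+2$ and $\theta\to0$.

Let $X_i$ and $X'_i$ be the contributions of one table. Without the cut-off, a program of width $W$ computes $X_i$. The cut-off changes $X_i$ only if $q(A)>q_{\max}$. By Lemmas~\ref{le:cells} and~\ref{le:cut}, the total variation distance between $X_i$ and $X_i'$ is at most $3\rho$.

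Both variables lie in $[0,(T+2)g^2b]$. So $e^{\theta X_i}$ and $e^{\theta X'_i}$ lie in $[C^{-1},C]$ for some $C=\exp(\bigo(g^2L))$, and their means differ by at most $3\rho C$. Since $X_i$ is a fixed function of the $i$-th vertex of the walk, Lemma~\ref{le:walk} bounds the relative error in the second claim by $(1+4\rho C^2)^l-1$. Finally, $\rho C^2\le\eps^3$ and $l\le\sigma^2$, so $l\rho C^2\le\eps v^2$.
\end{proof}

\begin{lemma}\label{le:accuracy}
For every good $c$, the estimate fails with probability at most $(1-1/g)\delta$.
\end{lemma}
\begin{proof}
Otherwise there is a sequence of counterexamples with $\eps\to0$. After passing to a subsequence, $v$ tends to some $v_0\in(0,\infty]$. Recall that $\delta\ge\phi(v^2/(1+\eta/2))$.

If $v_0=\infty$, apply Lemma~\ref{le:mgf} with $\theta=\pm\eps$. By Markov's inequality, Eq.~\ref{eq:fail} has probability at most $2\exp(-(\frac12-o(1))v^2)$. This is $o(\delta)$.

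If $v_0<\infty$, apply Lemma~\ref{le:mgf} with $\theta=t/\sigma$ for each fixed real $t$. The moment generating function of $(X-f(N))/\sigma$ tends to $e^{t^2/2}$, so this variable converges in distribution to a standard Gaussian. The probability of Eq.~\ref{eq:fail} therefore tends to
\[
\phi(v_0^2)<\phi\bigl(v_0^2/(1+\eta/2)\bigr)\le\liminf\delta.
\]
Since $g\to\infty$, both cases give a contradiction.
\end{proof}

\subsection{Space Usage\label{sec:space}}
The rough estimator takes $\bigo(g^2\ln(g/\delta)+\ln n)$ bits. The walk takes $\bigo(\ln n+g^6L^2+lg^3L)$ bits, and the cut-off levels take $\bigo(lL)$. We have
\[
lg^3L=\bigo(\eps g^2M+g^3L)\qquad\text{and}\qquad g^6L^2/\eps\le(g^6/\eps)^{3/2}+L^6=o(M)+\bigo(\ln n).
\]
So all these terms, and also $gb$, are $o(M)+\bigo(\ln n)$. Consequently
\begin{equation}\label{eq:lbg}
lbg\le(1+\eta+o(1))M/I(T)+\bigo(\ln n).
\end{equation}

Only the rows $j\ge q_i$ of table $i$ have to be stored. For a product distribution $\pi$ known to the decoder, arithmetic coding stores a bit string $x$ in $\ld(1/\pi(x))+\bigo(1)$ bits~\cite{ct}. We call $\ln(1/\pi(x))$ its \emph{cost}. We use the shorter of the following two codes, and spend one bit to say which.

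\paragraph{Worst-case code.} Give a bit in row $q+k$ probability $1/(1+e^{w_k})$ of being set. The cost of a table is
\[
\wt(Z,q)+b\sum_{k<J-q}\ln(1+e^{-w_k})\le b+b\sum_{k\in[J]}\Bigl(w_k(1-e^{-p_k})+\ln(1+e^{-w_k})\Bigr).
\]
If $p_k\ge\ln2$, the summand is $\ln2$. Otherwise it would equal $h(1-e^{-p_k})$ without the rounding of $w_k$, and the rounding adds at most $p_k/g$. Comparing a monotone sum with its integral bounds the cost by $b(gG(T)+\bigo(1))$. With Eq.~\ref{eq:lbg}, this proves the worst-case bound.

\paragraph{Average-case code.} For row $j$ put $t=Np_j$ and $t'=cp_j$. Give its bits probability $\rho+(1-2\rho)(1-e^{-t'})$ of being set. The decoder obtains $c$ from the rough estimator.

Suppose $c$ is good. Costs are non-negative, so we may charge for every bit of $Z(A)$. Each bit costs at most $\ln(\rho^{-1})$, and its distribution is within $\rho$ of ideal. We also have $t'\le e^{1/g}t$ and $1-e^{-t}\le e^{1/g}(1-e^{-t'})$. So the expected cost of a bit is at most
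\[
e^{1/g}\Bigl(te^{-t}-(1-e^{-t'})\ln(1-e^{-t'})\Bigr)+\bigo(\rho\ln(\rho^{-1})).
\]
The functions $te^{-t}$ and $-(1-e^{-t})\ln(1-e^{-t})$ are bounded and unimodal, and their sum is $h(e^{-t})$. Moreover, $J\rho\ln(\rho^{-1})=o(1)$. Summing over the rows gives an expected cost of at most $gH_0+\bigo(1)$ per column.

If $c$ is not good, which has probability at most $1/g$, the first code costs $\bigo(lbg)$. The total expected cost is thus at most $(1+o(1))lbgH_0$. With Eq.~\ref{eq:lbg}, this completes the proof of Theorem~\ref{th:overall}.\qed

\section{Extension to all accuracies\label{sec:ext}}
\begin{theorem}\label{th:final}
For every $\eta>0$ there is a constant $C$ such that, for all $n\ge3$, $0<\eps<1$ and $0<\delta\le1/2$, the following exist:
\begin{enumerate}
\item[(a)] an explicit mergeable $(\eps,\delta)$-estimator with expected space at most $(\kappa+\eta)M+C\ln(n/\delta)$ and worst-case space at most $C(M+\ln n)$;
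\item[(b)] an explicit mergeable $(\eps,\delta)$-estimator with worst-case space at most $(\kappa^*+\eta)M+C\ln(n/\delta)$.
\end{enumerate}
For $\eps$ below a threshold depending on $\eta$, the term $\ln(n/\delta)$ can be replaced by $\ln n$.
\end{theorem}
\begin{proof}
Apply Theorem~\ref{th:overall} with $\min(1,\eta/10)$ in place of $\eta$. For (a), take $T$ large, so that $I(T)$ is close to $I_0$. For (b), take the minimizer in the definition of $\kappa^*$. This proves the claims for $\eps\le\eps_0(\eta)$. For larger $\eps$, run the algorithm with accuracy $\eps_0$, which takes $\bigo(z^2+\ln n)$ bits. Explicitness is discussed in Section~\ref{sec:runtime}.
\end{proof}
Since $M\le2\eps^{-2}\ln(\delta^{-1})$, the coefficient of $\eps^{-2}\ln(\delta^{-1})$ can be taken to be $3.97$ in (a) and $4.92$ in (b).

\section{Optimality\label{sec:opt}}
The lower bound places no restriction on the seed length or the running time.

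\begin{theorem}\label{th:lower}
For every $\eta>0$ there is $\eps_0>0$ with the following property. If $\eps\le\eps_0$, $\delta\le1/2$ and $n\ge M/\eps_0$, then for every mergeable $(\eps,\delta)$-estimator there is a set $A\subseteq[n]$ such that $\tau_\omega(A)$ has expected length at least $(\kappa-\eta)M$.
\end{theorem}
\begin{proof}
Consider any sequence of estimators with $\eps\to0$ and $a:=M/n\to0$. Let $S$ be the largest expected length of a sketch. We must show that $S\ge(\kappa-o(1))M$. Apply Section~\ref{sec:info} with $U=[n]$, all rates equal to $1$, and $\gamma=\eps^{1/4}$. The quantities $H$, $r$ and $\Xi$ are now also averaged over the seed.

\emph{Step 1: small space limits $\Xi$.} A random bit string of expected length at most $S$ has entropy at most $\bar H:=S\ln2+\ln(e(S+1))$, where the second term bounds the entropy of the length. Conditioning on the seed does not increase entropy, so $H(s)\le\bar H$ for all $s$.

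An element that is free at time $s\ge1$ was free at time $1$ and has not arrived since. Hence $r(s)\le e^{1-s}r(1)$, and $\int_1^\infty r\le r(1)\le\bar H$. Lemmas~\ref{le:window} and~\ref{le:xi} give
\begin{equation}\label{eq:upper}
\int_0^\infty\expect\Xi(A_a,s)\frac{ds}s\le(1+o(1))\frac{I_0}{H_0}\bar H\ln(a^{-1}).
\end{equation}

\emph{Step 2: the estimate detects small changes of $s$.} Put $D:=\ln(a^{-1})$ and $\beta_0:=\sqrt\eps$. Fix $s\in[Da,1/D]$. All error terms below are uniform in $s$ and in $\beta\in[0,\beta_0]$.

The size of $A_{a+s(1+\beta)}$ is binomial with mean $\mu(\beta)=n(1-e^{-a-s(1+\beta)})$. Both $\mu(\beta)$ and $\mu'(\beta)$ equal $(1+o(1))ns$, and $\eps^2ns\ge Dz^2$. By the Chernoff bound, the size differs from $\mu(\beta)$ by more than $D^{-1/3}\eps\mu(\beta)$ with probability at most
\[
2\exp(-D^{1/3}z^2/4)=o(\delta).
\]
So the estimate $Y$ for this set satisfies $\size{Y-\mu(\beta)}\le(1+o(1))\eps ns$, except with probability $\delta'=(1+o(1))\delta$. Let $\hat\beta\in[0,\beta_0]$ minimize $\size{\mu(\hat\beta)-Y}$. Then $\size{\hat\beta-\beta}\le d$ for some $d=(1+o(1))\eps$, except with probability $\delta'$.

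\emph{Step 3: this forces $\Xi$ to be large.} Draw $\omega$, then $A=A_a$, and then the path of Lemma~\ref{le:control} for $\tau_\omega$. The law of $(\omega,A)$ does not depend on $\beta$. By part (i) of that lemma, $\hat\beta$ can be computed from this outcome with the guarantee of Step~2. By parts (ii) and (iii), Lemma~\ref{le:interval} applies with $\bar K=(1+\eps^{1/4})\expect\Xi(A_a,s)$. As $\beta_0/d\to\infty$, it yields
\[
\phi\bigl((1+o(1))\eps^2\bar K+o(1)\bigr)\le(1+o(1))\,\phi(z^2).
\]
For $K\le z^2$ we have $\phi(K)\ge e^{(z^2-K)/2}\phi(z^2)$. So the argument on the left is at least $z^2-o(1)$. Since $z^2>0.45$, we obtain
\[
\expect\Xi(A_a,s)\ge(1-o(1))M\qquad\text{for all }s\in[Da,1/D].
\]

This interval has logarithmic length $(1-o(1))\ln(a^{-1})$. Comparison with Eq.~\ref{eq:upper} gives $\bar H\ge(1-o(1))(H_0/I_0)M$. As $M\to\infty$, it follows that $S\ge(\kappa-o(1))M$.
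\end{proof}

Suppose $\eps\to0$, $\ln n=o(M)$ and $M=o(n)$. By Theorems~\ref{th:final} and~\ref{th:lower}, the optimal expected space is then $(\kappa+o(1))z^2\eps^{-2}$, with or without a random oracle.

\section{Runtime\label{sec:runtime}}
The tables have $lbJ$ cells in total, which is polynomial in $M$ and $\ln n$. Membership in a cell is decided in time polynomial in the seed length. Each operation decodes the tables, runs Algorithm~\ref{alg:main} and encodes the result. The last step of estimate is a binary search, for which a relative precision of $o(\eps)$ suffices. The other real parameters need only polynomially many bits, and the analysis is unaffected if a ceiling is overestimated by one. So all operations take time polynomial in $M$ and $\ln n$.

The operations are slower than those in~\cite{karayel}, and the $o(1)$ terms decay slowly. The construction is meant to identify the constant, and is not tuned for practical parameters.

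\section{Conclusion}
For mergeable cardinality estimation, compressed PCSA has the best possible leading constant in expected space. This holds for every failure probability $\delta\le1/2$, and removing the random oracle does not change the constant. The reason is that entropy and Fisher information are each controlled by the rate of state changes, and a single cell is extremal for both comparisons.

The main remaining question is the constant for worst-case space, which lies between $\kappa=1.980\ldots$ and $\kappa^*=2.459\ldots$. The lower bound of Jiang et al.~\cite{jwy} thins out heavily loaded cells. General union maps have no evident notion of the load of a cell, and I was not able to extend that argument to them. It would also be interesting to know whether a merge operation that does not satisfy Eq.~\ref{eq:merge} exactly can achieve a constant below $\kappa$.

\begin{thebibliography}{99}\small
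\bibitem{ams} N. Alon, Y. Matias, M. Szegedy. The space complexity of approximating the frequency moments. \emph{J. Comput. Syst. Sci.} 58(1), 1999.
\bibitem{aswz} R. Armoni, M. Saks, A. Wigderson, S. Zhou. Discrepancy sets and pseudorandom generators for combinatorial rectangles. FOCS 1996.
\bibitem{bjkst} Z. Bar-Yossef, T. S. Jayram, R. Kumar, D. Sivakumar, L. Trevisan. Counting distinct elements in a data stream. RANDOM 2002.
\bibitem{blasiok} J. B\l{}asiok. Optimal streaming and tracking distinct elements with high probability. \emph{ACM Trans. Algorithms} 16(1), 2020.
\bibitem{cohen} E. Cohen. All-distances sketches, revisited: HIP estimators for massive graphs analysis. \emph{IEEE Trans. Knowl. Data Eng.} 27(9), 2015.
\bibitem{ct} T. M. Cover, J. A. Thomas. \emph{Elements of Information Theory}, 2nd ed. Wiley, 2006.
\bibitem{fm} P. Flajolet, G. N. Martin. Probabilistic counting algorithms for data base applications. \emph{J. Comput. Syst. Sci.} 31(2), 1985.
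\bibitem{inw} R. Impagliazzo, N. Nisan, A. Wigderson. Pseudorandomness for network algorithms. STOC 1994.
\bibitem{jw} T. S. Jayram, D. P. Woodruff. Optimal bounds for Johnson--Lindenstrauss transforms and streaming problems with subconstant error. \emph{ACM Trans. Algorithms} 9(3), 2013.
\bibitem{jwy} B. Jiang, X. Wang, T. Yao. Fixed-capacity limits of linearizable mergeable cardinality sketches: tight bounds and CapPCSA. arXiv:2611.40912, 2026.
\bibitem{knw} D. M. Kane, J. Nelson, D. P. Woodruff. An optimal algorithm for the distinct elements problem. PODS 2010.
\bibitem{karayel} E. Karayel. An embarrassingly parallel optimal-space cardinality estimation algorithm. arXiv:2307.00985, 2023.
\bibitem{lang} K. J. Lang. Back to the future: an even more nearly optimal cardinality estimation algorithm. arXiv:1708.06839, 2017.
\bibitem{lu} C.-J. Lu. Improved pseudorandom generators for combinatorial rectangles. ICALP 1998.
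\bibitem{mckean} H. P. McKean. Application of Brownian motion to the equation of Kolmogorov--Petrovskii--Piskunov. \emph{Comm. Pure Appl. Math.} 28, 1975.
\bibitem{mrsv} J. Murtagh, O. Reingold, A. Sidford, S. Vadhan. Deterministic approximation of random walks in small space. APPROX/RANDOM 2019.
\bibitem{pw} S. Pettie, D. Wang. Information theoretic limits of cardinality estimation: Fisher meets Shannon. STOC 2021; arXiv:2007.08051.
\bibitem{pwy} S. Pettie, D. Wang, L. Yin. Non-mergeable sketching for cardinality estimation. ICALP 2021; arXiv:2008.08739.
\bibitem{sm} B. Scheuermann, M. Mauve. Near-optimal compression of probabilistic counting sketches for networking applications. DIALM-POMC 2007.
\bibitem{schied} A. Schied. A control problem with fuel constraint and Dawson--Watanabe superprocesses. \emph{Ann. Appl. Probab.} 23(6), 2013.
\bibitem{sw} C. Stein, A. Wald. Sequential confidence intervals for the mean of a normal distribution with known variance. \emph{Ann. Math. Statist.} 18(3), 1947.
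\bibitem{ting} D. Ting. Streamed approximate counting of distinct elements: beating optimal batch methods. KDD 2014.
\bibitem{vadhan} S. Vadhan. Pseudorandomness. \emph{Found. Trends Theor. Comput. Sci.} 7, 2012.
\bibitem{wu} L. Wu. A new modified logarithmic Sobolev inequality for Poisson point processes and several applications. \emph{Probab. Theory Related Fields} 118, 2000.
\end{thebibliography}

\appendix
\section{Proof of Lemma~\ref{le:interval}\label{apx:interval}}
\begin{proof}
Rescale $\beta$ so that $d=1$. This multiplies $K$ and $\bar K$ by $d^2$. Write the new range of $\beta$ as $[0,D^2]$, where $D\to\infty$, and put $K':=K+1/D$. Draw $\beta$ uniformly from this range, and then an outcome from $Q_\beta$. The posterior density of $\beta$ is proportional to $\ell_\beta$. Let $\mathcal F$ be the event $\size{\hat\beta-\beta}>1$, and let $\mathcal G$ be the event $D\le\hat\beta\le D^2-D$.

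Fix an outcome in $\mathcal G$. The function
\[
t\mapsto\bigl(\ell_{\hat\beta+t}+\ell_{\hat\beta-t}\bigr)e^{K't^2/2}
\]
is even on $[-D,D]$. It is also convex, being a sum of two log-convex functions. So it is non-decreasing on $[0,D]$. The posterior probability of $\mathcal F$ is therefore at least
\[
\frac{\int_1^De^{-K't^2/2}\,dt}{\int_0^De^{-K't^2/2}\,dt}\ge\phi(K')-\phi(D^2K')\ge\bigl(1-e^{-(D^2-1)/(2D)}\bigr)\phi(K').
\]
The last step uses $K'\ge1/D$ and the monotonicity of $e^{K/2}\phi(K)$.

Let $\mathcal E:=\mathcal F\cup\mathcal G$. Since $\phi\le1$,
\[
\delta'\ge\prob(\mathcal F\cap\mathcal G)+\prob(\mathcal F\setminus\mathcal G)\ge(1-o(1))\expect\bigl(\phi(K')[\mathcal E]\bigr).
\]
Outside $\mathcal E$, the parameter $\beta$ is within $D+1$ of an endpoint of its range. Hence $\prob(\mathcal E)\ge1-2(D+1)/D^2$. As $\phi$ is convex and decreasing, Jensen's inequality gives
\[
\expect\bigl(\phi(K')[\mathcal E]\bigr)\ge\prob(\mathcal E)\,\phi\Bigl(\frac{\bar K+1/D}{\prob(\mathcal E)}\Bigr).
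\]
Undoing the rescaling proves the lemma.
\end{proof}
\end{document}
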